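\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gM}{\mathfrak M}
\newcommand{\WKB}{\widehat{\mathcal W}_X(0)}
\newcommand{\Lt}{\otimes^{\mathbb L}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Def}{Def}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
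\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Dfn}[subsection]{Definition}
\newtheorem{Ex}[subsection]{Example}
\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{custom}{}
\numberwithin{equation}{section}

\title[Singular Lagrangian cycles]{Singular Lagrangian cycles and the variational Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the variational Hodge conjecture for the characteristic cycle of a simple holonomic module over the canonical deformation quantization of a projective symplectic manifold. The cycle may be reducible, non-reduced and arbitrarily singular, and no semiregularity is assumed. Wherever its class remains a Hodge class, it remains the class of an effective Lagrangian cycle.
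\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \cite{Vo92} Voisin proved that a Lagrangian submanifold of an irreducible symplectic manifold deforms over the whole locus where its class remains of Hodge type. Lehn developed a Hodge theory over Artin rings \cite{Le12} in order to carry this over to singular subvarieties, and treated locally trivial deformations of simple normal crossing Lagrangians in \cite{Le16}. Recently H\"oring, Lazi\'c and Lehn obtained unobstructedness and smoothing theorems for certain normal crossing Lagrangians \cite{HLL26}.

These results are instances of Grothendieck's variational Hodge conjecture, which predicts that an algebraic class stays algebraic in a smooth projective family as long as it stays a Hodge class. For cycles with worse singularities the main tool has been the semiregularity theorem \cite{Bl72,BF03,Pe26}, which requires the injectivity of a map defined on an obstruction space.

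We use a hypothesis of a different kind. A holomorphic symplectic manifold $X$ has a canonical deformation quantization $\WKB$ over $\C[[\hbar]]$, see \cite{PS04,KS12}. A holonomic module $M$ over it has a characteristic cycle, namely the cycle of the coherent sheaf $M/\hbar M$. This is an effective Lagrangian cycle. We call $M$ \emph{simple} if it becomes irreducible when $\hbar$ is inverted. Our main result is

\begin{custom}[Theorem \ref{thm main}]
Let $f:\sX\to S$ be a smooth projective morphism to a smooth connected complex variety, and let $X$ be a fibre which is holomorphic symplectic of dimension $2n$. Let $\gamma\in H^{2n}(X,\Z)$ be the class of the characteristic cycle of a simple holonomic $\WKB$-module. If $\gamma$ extends to a flat family of Hodge classes $\gamma_s$, then every $\gamma_s$ is the class of an effective Lagrangian cycle on $X_s$.
\end{custom}

There is no condition on the singularities, the multiplicities or the number of components. The individual components need not keep Hodge classes. The manifold $X$ need not be irreducible symplectic, so that abelian varieties and Lagrangian correspondences in products are allowed. For irreducible symplectic $X$ we also obtain the non-projective deformations.

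\begin{custom}[Theorem \ref{thm kuranishi}]
Let $X$ be a projective irreducible symplectic manifold and let $\gamma$ be as above. In the Kuranishi space of $X$, the locus where $\gamma$ is the class of an effective Lagrangian cycle is the Hodge locus of $\gamma$.
\end{custom}

Holonomic modules exist on Lagrangian submanifolds with a square root of the canonical bundle \cite{DS07,BGKP}. They are stable under convolution \cite{KS12}, and they occur with very singular supports in the study of Lagrangian fibrations \cite{MSY26}. If the support is irreducible, simplicity can be dropped at the cost of a multiple (Corollary \ref{cor irreducible}). Corollary \ref{cor codim three} is a purely geometric consequence, which allows arbitrary singularities in codimension three.

The proof never computes an obstruction. We place the quantization in a formal family with parameters $(\hbar,t)$, where $t$ is the period of a commutative deformation of $X$. At the points $t=2\pi i\hbar\lambda$, with $\lambda$ an integral class and $\lambda\cup\gamma=0$, the module $M$ reappears up to a twist. Since $M$ is simple, each of these twists has a lattice with semistable reduction. Semistable objects form a \emph{proper} formal scheme over the parameter space, and the above points are Zariski dense. So semistable objects exist over every parameter, in particular along $\hbar=0$.

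Several ingredients have earlier sources. Semistable reduction is due to Langton \cite{La75}, and Simpson applied it to $\lambda$-connections \cite{Si97}. The joint period map for deformations and quantizations goes back to Kaledin--Verbitsky and Bezrukavnikov--Kaledin \cite{KaV02,BK04}. Exploiting the Zariski density of integral translates of a quantization parameter is a familiar device in representation theory, see for instance \cite{Lo16}. The generator in section \ref{sec moduli} is that of \cite{Pet12,LV13}. As far as we know, these ideas have not been combined before to deform algebraic cycles.

Section \ref{sec holonomic} recalls holonomic modules and proves semistable reduction for them. In section \ref{sec periods} we construct the family of quantizations and the translates of $M$. This is where Hodge theory over Artin rings enters. Section \ref{sec moduli} treats moduli of semistable objects over Artin rings, and section \ref{sec cycles} contains the proofs of the theorems. Three algebraic lemmas are collected in the appendix.

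\section*{Notations and conventions}

Throughout, $(X,\sigma)$ is a connected complex projective manifold of dimension $2n$ with a holomorphic symplectic form, and $H$ is a very ample divisor on $X$. We put $k=\C[[\hbar]]$. Sheaves are taken in the classical topology, and we use GAGA without further mention. \emph{Semistable} means pure and Gieseker semistable with respect to $H$. The $n$-cycle of a coherent sheaf $F$ of dimension at most $n$ is denoted by $[F]$. The Hodge filtration is denoted by $\Fil^\bullet$.

\v Cech cochains refer to a sufficiently fine finite open cover $\{U_a\}$ of $X$ all of whose non-empty intersections are Stein and contractible. The \v Cech differential is $\delta$.

\section{Holonomic modules}\label{sec holonomic}

We recall what we need about deformation quantization modules. The general reference is \cite{KS12}.

Let $A$ be a sheaf of algebras and $c$ a $2$-cocycle of central units. A \emph{$c$-twisted $A$-module} consists of $A$-modules $M_a$ on $U_a$ and isomorphisms $s_{ab}:M_b\to M_a$ on $U_{ab}$ with $s_{ab}s_{bc}=c_{abc}s_{ac}$. Refining the cover does not change the category of these objects.

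\begin{Dfn}
A \emph{quantization} of $X$ is a pair $(A,c)$. Here $A$ is a sheaf of $k$-algebras with $A/\hbar A=\sO_X$, locally isomorphic to $\sO_X[[\hbar]]$ with a star product, such that $\hbar^{-1}[\,,\,]$ induces the Poisson bracket of $\sigma$. The second entry $c$ is a constant $2$-cocycle with values in $1+\hbar k$. A \emph{module} over the quantization is a $c$-twisted $A$-module.
\end{Dfn}

\begin{Lem}\label{lem cocycles}
\begin{enumerate}
\item Every $2$-cocycle with values in $A$ is the sum of a coboundary and a constant cocycle whose class lies in $H^{0,2}(X)\otimes k$.
\item Every DQ-algebroid quantizing $(X,\sigma)$ with reduction $\sO_X$, in particular $\WKB$, is equivalent to the algebroid of a pair $(A,c)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The subspace $H^{0,2}\subset H^2(X,\C)$ maps isomorphically to $H^2(X,\sO_X)$. This gives (1) modulo $\hbar$, and (1) follows by successive approximation.

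An algebroid as in (2) is given by star algebras $A_a$, isomorphisms $f_{ab}\equiv\mathrm{id}$ and units $e_{abc}\equiv 1$ modulo $\hbar$. They satisfy $f_{ab}f_{bc}=\Ad(e_{abc})f_{ac}$ and a cocycle condition. Suppose that $e=c\,(1+\hbar^jo)$ for a constant cocycle $c$ and some $j\geq1$. Then $o$ is a cocycle modulo $\hbar$, hence a constant cocycle plus a coboundary. We absorb the first summand into $c$ and remove the second by composing the $f_{ab}$ with inner automorphisms by units in $1+\hbar^jA_a$. This increases $j$. In the limit $e=c$ is central, and the $A_a$ glue to a sheaf.
\end{proof}

Coherent modules over a quantization form a noetherian abelian category and are $\hbar$-adically complete. If $(N_j)$ is a system of coherent modules with $N_{j+1}/\hbar^j=N_j$, then its limit $N$ is coherent and $N/\hbar^j=N_j$, see \cite[\S1.2]{KS12}. By Gabber's theorem, the support of a coherent module without $\hbar$-torsion is coisotropic \cite[\S2.3]{KS12}.

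\begin{Dfn}
A \emph{holonomic module} is a non-zero coherent module $M$ without $\hbar$-torsion whose support is a Lagrangian subvariety, possibly reducible. Its \emph{characteristic cycle} is $[M]:=[M/\hbar M]$. A \emph{lattice} in $M$ is a coherent submodule containing $\hbar^jM$ for some $j$. We call $M$ \emph{simple} if every non-zero coherent submodule is a lattice.
\end{Dfn}

Simplicity in this sense does not mean multiplicity one. The following consequence of the algebraic index theorem \cite{BNT02} is due to Baranovsky and Ginzburg. For the analytic version used here see \cite[Cor.~3.6]{MSY26}.

\begin{Thm}[\textbf{Baranovsky--Ginzburg}]\label{thm index}
If $M$ is a holonomic $\WKB$-module, then $\ch(M/\hbar M)\sqrt{\td(X)}$ lies in $H^{2n}(X,\Q)$. Hence it is the class of $[M]$.
\end{Thm}

The next proposition is the only place where simplicity is used. We follow the proof of Langton's theorem in \cite[\S2.B]{HL10}.

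\begin{Prop}\label{prop langton}
A simple holonomic module $M$ over any quantization has a lattice $M'$ such that $M'/\hbar M'$ is semistable and has the same cycle and Hilbert polynomial as $M/\hbar M$.
\end{Prop}

\begin{proof}
For a sheaf $G$ of dimension at most $n$ let $P_G(m)$ be its Hilbert polynomial and let $\mu(G)$ be the degree of $[G]$. Put $F=M/\hbar M$ and
\[
\Delta(G)=\mu(F)P_G-\mu(G)P_F .
\]
Let $\Delta_e(G)$ be the sum of the terms of degree at least $e$ in $\Delta(G)$. These functions are additive, and we order their values lexicographically. We show by descending induction on $e$ that there is a lattice, with the same cycle and Hilbert polynomial, such that $\Delta_e\leq0$ on all subsheaves of its reduction. For $e=n$ this is trivial, and for $e=0$ it is the assertion.

Let $M_0$ be such a lattice for $e+1$ and let $F_0$ be its reduction. On the subsheaves of $F_0$ the function $\Delta$ attains a maximum, by the Harder--Narasimhan filtration of $F_0$ modulo its torsion. Hence so does $\Delta_e$. This maximum is $c_0m^e$ with $0\leq c_0\in\frac1{n!}\Z$. Suppose that $c_0>0$. Let $G_0$ be maximal among the subsheaves where the maximum is attained, and put $Q_0=F_0/G_0$. Then $\Delta_e<0$ on all non-zero subsheaves of $Q_0$. In particular, $Q_0$ is pure of dimension $n$, and $Q_0\neq0$ because $\Delta_e(F_0)=0$.

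Put $M_1=\ker(M_0\to Q_0)$ and $F_1=M_1/\hbar M_1$. There is an exact sequence
\[
0\to Q_0\xrightarrow{\ \hbar\ }F_1\to G_0\to0 .
\]
It shows that $F_1$ has the same cycle and Hilbert polynomial as $F_0$, and that $\Delta_e\leq c_0m^e$ on subsheaves of $F_1$. Moreover, equality is only possible for subsheaves meeting $Q_0$ trivially. Iterating, we obtain $M_i$, $G_i$, $Q_i$ and a non-increasing sequence $c_i$. We are done if some $c_i$ is zero.

Otherwise we may assume that $c_i$ is a positive constant. Then $G_{i+1}\subset G_i$, $Q_i\subset Q_{i+1}$ and $Q_{i+1}/Q_i\cong G_i/G_{i+1}$. We may also assume that $\mu(G_i)$ is constant. Then $G_i/G_{i+1}$ has dimension less than $e$, so at most $n-2$. The pure sheaves $Q_i$ therefore have a common reflexive hull \cite[\S1.1]{HL10}, and their chain is stationary. After renumbering, $\hbar^i:Q_0\to Q_i=M_i/M_{i+1}$ is an isomorphism for all $i$.

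Thus $M_i=M_{i+1}+\hbar^iM_0$, and $N=\varprojlim M_0/M_i$ is a coherent quotient of $M_0$ with $\hbar^iN/\hbar^{i+1}N=Q_i\neq0$. The kernel of $M_0\to N$ is non-zero because $G_0\neq0$. It is not a lattice because no power of $\hbar$ kills $N$. This contradicts simplicity.
\end{proof}

\section{Periods and translation}\label{sec periods}

We fix a holonomic module $M$ over a quantization $(A,c)$. We denote its support by $Y$, its reduction by $F$ and the class of $[M]$ by $\gamma$. The aim of this section is to construct a family of quantizations which contains a given commutative deformation of $X$, and many members of which carry a copy of $M$.

\subsection{The annihilator of the cycle}
We put
\[
V=\{\eta\in H^2(X,\Q):\eta\gamma=0\},\qquad T=\ker\big(H^2(X,\Q)\to H^2(Y,\Q)\big).
\]

\begin{Lem}\label{lem annihilator}
The subspaces $T\subset V$ are Hodge substructures. We have $T\cdot\ch(F)=0$ and $\sigma\in T_\C$. Moreover, $V=T\oplus N$ where $N$ is spanned by classes of line bundles. In particular $V^{0,2}\subset T_\C$.
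\end{Lem}

\begin{proof}
Let $\widetilde Y$ be the disjoint union of resolutions of the components of $Y$. By \cite[Prop.~8.2.7]{De74}, $T$ is the kernel of $H^2(X,\Q)\to H^2(\widetilde Y,\Q)$. So it is a Hodge substructure, and $T_\C$ contains $\sigma$. As $\ch(F)$ comes from cohomology with support in $Y$, it is killed by $T$. In particular $T\subset V$.

Let $\alpha\in V^{2,0}$ and $n\geq2$. Then $\alpha\bar\alpha H^{n-2}\gamma=0$. This number is a positive combination of the non-negative integrals of $\alpha\bar\alpha H^{n-2}$ over the components of $\widetilde Y$. So $\alpha$ vanishes on $\widetilde Y$, which is also clear for $n=1$. Hence $V/T$ is of type $(1,1)$, and we take for $N$ a Hodge substructure complementary to $T$.
\end{proof}

We will assume that
\begin{equation}\label{star}
V\cdot\ch(F)=0. \tag{$*$}
\end{equation}

\begin{Lem}\label{lem star}
Condition \eqref{star} holds if $M$ is a $\WKB$-module. If $Y$ is irreducible, it holds for any quantization.
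\end{Lem}

\begin{proof}
The first claim follows from Theorem \ref{thm index}. Let $Y$ be irreducible and let $L$ be a line bundle with class in $N$. Then $L\cdot H^{n-1}\cdot Y=0$, and $L^2\cdot H^{n-2}\cdot Y=0$ if $n\geq2$. These equalities imply that $L|_Y$ is numerically trivial \cite[Thm 9.6.3]{Kl05}. So the class of $L$ vanishes on $\widetilde Y$, and $V=T$.
\end{proof}

\subsection{Symplectic deformations}\label{subsec symplectic}
Let $R$ be a formal power series ring over $\C$ with maximal ideal $\gn$. A \emph{symplectic deformation} $(\sX_R,\sigma_R)$ is a compatible system of deformations of $X$ over the rings $R/\gn^j$, with closed relative $2$-forms extending $\sigma$. Its de Rham cohomology is $H^*(X,\C)\otimes R$, and the Gauss--Manin connection is differentiation of the coefficients. The Hodge spectral sequence degenerates, and its terms are free and compatible with base change. This is \cite[Thm 5.5]{De68}; for the K\"ahler case see \cite[\S4]{Le12}.

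By Moser's argument, $(\sX_R,\sigma_R)$ is trivial over each $U_a$. So it is obtained by gluing along Hamiltonian automorphisms $\exp\{h_{ab},\cdot\}$, where $h_{ab}\in\gn\,\sO(U_{ab})\widehat\otimes R$. If $*$ denotes the Campbell--Hausdorff product, we have
\begin{equation}\label{eq classical}
h_{ab}*h_{bc}=r_{abc}+h_{ac}
\end{equation}
for a constant cocycle $r$ with values in $\gn$. Conversely, a solution of \eqref{eq classical} defines a symplectic deformation.

\begin{Lem}\label{lem period}
There is a universal sign $\varepsilon$ such that $[\sigma_R]=\sigma+\varepsilon[r]$ in $H^2(X,\C)\otimes R$. For every coordinate derivation $\partial$ of $R$, the class $\partial[\sigma_R]$ lies in $\Fil^1$.
\end{Lem}

\begin{proof}
The lifts of $\partial$ to two charts differ by the Hamiltonian vector field of the function $y_{ab}=(\partial e^{h_{ab}})e^{-h_{ab}}$. Differentiating \eqref{eq classical} gives $\delta y=\partial r$ on $\sX_R$. As $\sigma_R$ is constant in each chart, $\partial[\sigma_R]$ is represented up to sign by the cochain of $1$-forms $dy_{ab}$. So it lies in $\Fil^1$. In the \v Cech--de Rham complex this cochain is cohomologous to $\pm\delta y=\pm\partial r$. Hence the two sides of the formula have the same derivatives, and they agree modulo $\gn$.
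\end{proof}

\subsection{A family of quantizations}\label{subsec family}
We now fix a symplectic deformation $(\sX_u,\sigma_u)$ over $\C[[u]]$ such that $[\sigma_u]\gamma=0$. Let $(h,r)$ be gluing data for it. By Lemma \ref{lem period} we have $[r]\in V\otimes u\C[[u]]$. Let $\tau_0(u)$ be the component of $[r]$ in $\Fil^1V_\C$ with respect to the decomposition $V_\C=\Fil^1V_\C\oplus V^{0,2}$. We choose a basis $\eta_1,\dots,\eta_l$ of $\Fil^1V_\C$ and put
\[
R=\C[[t_1,\dots,t_l,u]],\qquad B=R[[\hbar]],\qquad \tau=\tau_0(u)+\sum t_i\eta_i .
\]
Let $\gn\subset R$ and $\gm\subset B$ be the maximal ideals. Put $I=(\hbar,t_1,\dots,t_l)\subset B$, so that $B/I=\C[[u]]$. We equip $\gn A[[t,u]]$ with the Lie bracket $\hbar^{-1}[\,,\,]$. It is pronilpotent and has a Campbell--Hausdorff product $*$.

\begin{Lem}\label{lem family}
There are a cochain $x$ with values in $\gn A[[t,u]]$ and a constant cocycle $p$ with values in $\gn B$ such that
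\begin{equation}\label{eq quantum}
x_{ab}*x_{bc}=p_{abc}+x_{ac},
\end{equation}
the pair $(x,p)$ reduces to $(h,r)$ modulo $I$, and $[p]=\tau+\varphi$ with $\varphi\in H^{0,2}\otimes\gn B$.
\end{Lem}

\begin{proof}
Put $J_j=I\cap\gn^jB$. We start with any lift $x$ of $h$ to $uA[[u]]$ and with $p=r+\sum t_i\eta_i$, where we have chosen cocycles representing the $\eta_i$. Then \eqref{eq quantum} holds modulo $J_1$.

Suppose that it holds modulo $J_j$. Since $\gn J_j\subset J_{j+1}$, the error is central modulo $J_{j+1}$. By associativity it is a $2$-cocycle with values in $A\otimes_kJ_j/J_{j+1}$. The $k$-module $J_j/J_{j+1}$ is free of finite rank. By Lemma \ref{lem cocycles}~(1) we can remove the error by changing $x$ by a cochain with coefficients in $J_j$, and $p$ by a cocycle with values in $J_j$ and class in $H^{0,2}\otimes J_j$. The corrections converge $\gn$-adically.
\end{proof}

\begin{Lem}\label{lem transversality}
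The reduction $\varphi_0$ of $\varphi$ modulo $\hbar$ lies in $V^{0,2}\otimes\gn$.
\end{Lem}

\begin{proof}
Modulo $\hbar$, the pair $(x,p)$ defines a symplectic deformation over $R$ with $[\sigma_R]=\sigma+\varepsilon(\tau+\varphi_0)$. Put $\psi=[\sigma_R]\gamma=\varepsilon\varphi_0\gamma$. This class lies in $H^{n,n+2}(X)\otimes\gn$. We assume that $\psi\equiv0$ modulo $\gn^j$ and prove the same modulo $\gn^{j+1}$.

For $i<n$, wedge product with $\sigma_R$ is split injective on the sheaf of relative $i$-forms, because $\sigma_R^{n-i}:\Omega^i\to\Omega^{2n-i}$ is an isomorphism. So $[\sigma_R]$ acts injectively on the $i$-th graded piece of the Hodge filtration over $R/\gn^j$. Hence $\gamma\in\Fil^n$ modulo $\gn^j$. By Lemma \ref{lem period},
\[
\partial\psi=\partial[\sigma_R]\cdot\gamma\in\Fil^{n+1}\quad\text{modulo }\gn^j
\]
for all coordinate derivations $\partial$. By Nakayama's lemma, the constant submodule $\bigoplus_{i\leq n}H^{i,2n+2-i}(X)\otimes R$ is a complement of $\Fil^{n+1}$. It contains $\partial\psi$. Thus $\partial\psi\equiv0$ modulo $\gn^j$ for all $\partial$, and $\psi\equiv0$ modulo $\gn^{j+1}$.
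\end{proof}

By this lemma there is a constant cocycle $q$ with values in $\gn B$ such that
\begin{equation}\label{eq q}
[p]-\hbar[q]\in\tau+V^{0,2}\otimes\gn B .
\end{equation}
If $H^{0,2}\subset V_\C$, we take $q=0$.

Let $\sA$ be the sheaf of $B$-algebras obtained by gluing the sheaves $A[[t,u]]|_{U_a}$ along the automorphisms $\exp(\hbar^{-1}[x_{ab},\cdot])$. They satisfy the cocycle condition since $p$ is central. We put $\kappa=c\,e^q$, and all modules over $\sA$ will be $\kappa$-twisted. The sheaf $\sA$ is flat over $B$. We have $\sA/\gm\sA=\sO_X$, and $\sA/I\sA$ is the structure sheaf of $\sX_u$.

\subsection{Translation}
The elements $\hbar$, $u$ and the coordinates of $\tau$ form a regular system of parameters of $B$. For $z\in\C$, $\xi\in\Fil^1T_\C$ and the class $\lambda\in N$ of a line bundle we define a homomorphism
\begin{equation}\label{eq points}
y:B\to k,\qquad \hbar\mapsto\hbar,\quad u\mapsto z\hbar,\quad \tau\mapsto\hbar\,(2\pi i\lambda+\xi).
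\end{equation}
The pairs $(z,2\pi i\lambda+\xi)$ are Zariski dense in $\C\times\Fil^1V_\C$. Evaluating the lowest homogeneous part of a power series, we see that the kernels of the homomorphisms \eqref{eq points} intersect in zero. For each of them, $\sA_y=\sA\otimes_{B,y}k$ together with $y(\kappa)$ is a quantization of $X$.

\begin{Prop}\label{prop translation}
Assume that $M$ is simple and satisfies \eqref{star}. For every $y$ as in \eqref{eq points} there is a holonomic $\sA_y$-module whose reduction is semistable and has the same cycle and Hilbert polynomial as $F$.
\end{Prop}

\begin{proof}
As $y(\gn)\subset\hbar k$, the element $\theta_{ab}=y(x_{ab})/\hbar$ is a section of $A$. Its exponential $e_{ab}$ is a unit of $A$. Indeed, the star product is bidifferential, so each $\hbar$-coefficient of $\exp(s\theta_{ab})$ converges to an entire function of $s\in\C$. For the same reason the formal identities between exponentials hold at $s=1$. Therefore $\sA_y$ is glued from copies of $A$ along the \emph{inner} automorphisms $\Ad(e_{ab})$, and
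\[
e_{ab}e_{bc}=\exp\big(y(p_{abc})/\hbar\big)\,e_{ac}.
\]

Let $\ell$ be an integral cocycle representing $\lambda$. By \eqref{eq q} and Lemma \ref{lem annihilator} we have
\[
y(p)/\hbar=y(q)+2\pi i\ell+b,
\]
where the class of $b$ lies in $T\otimes k$. After refining the cover, $b|_Y=\delta v$ for a locally constant $k$-valued cochain $v$ on $Y$. Since $M=(M_a,s_{ab})$ is supported on $Y$, we can define
\[
s'_{ab}=\exp(-v_{ab})\,e_{ab}\,s_{ab}.
\]
These maps are semilinear with respect to $\Ad(e_{ab})$, and they satisfy $s'_{ab}s'_{bc}=y(\kappa_{abc})s'_{ac}$. So $M_y=(M_a,s'_{ab})$ is a holonomic $\sA_y$-module. The maps $s_{ab}$ and $s'_{ab}$ differ by the action of units of $A$. Hence $M$ and $M_y$ have the same submodules, and $M_y$ is simple.

Let a bar denote reduction modulo $\hbar$. The sheaf $M_y/\hbar M_y$ is obtained from $F$ by multiplying the gluing maps by $\exp(\bar\theta-\bar v)$. In particular it has the same cycle. Since $y(q)\in\hbar k$, we have $\delta(\bar\theta-\bar v)=2\pi i\ell$ along $Y$. Choose a holomorphic cochain $g$ with $\delta g=2\pi i\ell$, and let $L$ be the line bundle with transition functions $\exp(g)$. Twisting $F\otimes L$ by the cocycles $\exp\big(s(\bar\theta-\bar v-g)\big)$, $s\in\C$, gives a flat family which joins $F\otimes L$ to $M_y/\hbar M_y$. By \eqref{star} we have $\ch(F\otimes L)=\ch(F)$. So $M_y/\hbar M_y$ has the Hilbert polynomial of $F$, and we conclude by Proposition \ref{prop langton}.
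\end{proof}

\section{Semistable objects over Artin rings}\label{sec moduli}

We keep the family $(\sA,\kappa)$ over $B$ and show that its semistable objects form a proper formal scheme. The polarization $H$ need not deform with $\sA$, so we cannot use a Quot scheme. Instead we deform the derived category and use a projective moduli space only on the central fibre.

\subsection{A generator}
For a finite local $B$-algebra $C$ we put $\sA_C=\sA\otimes_BC$. We regard $G=\bigoplus_{i=0}^{2n}\sO_X(iH)$ as an $\sA$-module killed by $\gm$. Let $E$ be a cofibrant model of the dg $B$-algebra $\RHom_\sA(G,G)$, and put
\[
G_C=G\Lt_BC,\qquad E_C=E\otimes_BC .
\]
As $B$ is regular, $C$ is a perfect complex of $B$-modules. Hence
\[
E_C\simeq\RHom_\sA(G,G\Lt_BC)\simeq\RHom_{\sA_C}(G_C,G_C).
\]

\begin{Lem}\label{lem generator}
The complex $G_\C$ generates $D^b_{\mathrm{coh}}(X)$ as a thick subcategory.
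\end{Lem}

\begin{proof}
Let $z_1,\dots,z_d$ be a regular system of parameters of $B$. Put $B_{(i)}=B/(z_{i+1},\dots,z_d)$ and $P_i=G\Lt_{B_{(i)}}\C$. Then $P_d=G_\C$, and $P_0=G$ is a generator by \cite[Thm 4]{Or09}. The complex $G\Lt_{B_{(i)}}B_{(i-1)}$ has cohomology $G$ in degrees $0$ and $-1$. So $P_i$ is, up to shift, the cone of a morphism $o:P_{i-1}\to P_{i-1}[2]$ in $D^b_{\mathrm{coh}}(X)$. A power of $o$ vanishes, because $\RHom(P_{i-1},P_{i-1})$ is bounded. The cone of this power lies in the thick subcategory generated by $P_i$ and has $P_{i-1}$ as a summand. The lemma follows by induction.
\end{proof}

\subsection{The stacks $\sM_C$}
By Lemma \ref{lem generator}, the functors $\RHom(G_\C,-)$ and $-\Lt_{E_\C}G_\C$ are inverse equivalences between $D^b_{\mathrm{coh}}(X)$ and the perfect $E_\C$-modules. So $E_\C$ is smooth and proper. Let $C$ be Artinian. We apply Lemma \ref{lem nakayama} to $E_C$ as a $C$-module and as a bimodule, and find that $E_C$ is smooth and proper over $C$.

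To\"en and Vaqui\'e \cite[Cor.~2.13, Thm 3.6]{TV07} proved that the dg modules over a smooth and proper dg algebra which are perfect over the base form a locally geometric stack, locally of finite presentation. We use its classical truncation. It is compatible with base change in $C$, so its underlying topological space does not depend on $C$. For $C=\C$ it is the stack of perfect complexes on $X$.

Let $\sM$ be a union of connected components of the stack of semistable sheaves on $X$ with a fixed Hilbert polynomial. It is open in the stack of perfect complexes. We denote by $\sM_C$ the corresponding open substack over $C$. Its objects have no negative self-extensions, so it is an Artin stack of finite type over $C$. It satisfies $\sM_C\times_C\Spec\C=\sM$.

\begin{Prop}\label{prop proper}
There is a formal scheme $\gM$, proper over $\Spf B$, such that for every ideal $J\subset\gm$ we have
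\[
\Gamma(\gM\times_BB/J,\sO)=\varprojlim_j\Gamma(\sM_{B/(J+\gm^j)},\sO).
\]
\end{Prop}

\begin{proof}
The stack $\sM$ is a quotient $[Q/\mathrm{GL}]$, and $Q$ has a projective good quotient $\overline M$, see \cite[\S4.3]{HL10}. Let $\pi:\sM\to\overline M$ be the natural map. Since $\mathrm{GL}$ is linearly reductive, $\pi_*$ preserves coherence and coherent sheaves have no higher direct images. Moreover, $\pi_*\sO=\sO_{\overline M}$.

We regard $\pi$ as a continuous map on each $\sM_C$. A coherent sheaf on $\sM_C$ has a finite filtration whose quotients are coherent sheaves on $\sM$. So $\pi_*$ is exact on coherent sheaves on $\sM_C$. Put $\sO_C=\pi_*\sO_{\sM_C}$. Exactness gives $\sO_{C/J}=\sO_C/J\sO_C$, and it shows that the sheaves $\gm^i\sO_C/\gm^{i+1}\sO_C$ are coherent on $\overline M$. Therefore $(\overline M,\sO_C)$ is a scheme, a nilpotent thickening of $\overline M$ of finite type over $C$. For $C=B/\gm^j$ these schemes form an adic system. Its limit is the required formal scheme.
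\end{proof}

\begin{Prop}\label{prop closed}
Suppose that for every $y$ as in \eqref{eq points} there is a holonomic $\sA_y$-module whose reduction lies in $\sM$. Then there are a finite extension $W=\C[[w]]$ of $B/I=\C[[u]]$ and a compatible system of coherent $\sA_{W/w^j}$-modules $\sF_j$, flat over $W/w^j$, with $\sF_1\in\sM$.
\end{Prop}

\begin{proof}
Let $M'$ be such a module for $y$. The $E_k$-module $\RHom(G_k,M')$ reduces to $\RHom(G_\C,M'/\hbar M')$ modulo $\hbar$. By Lemma \ref{lem nakayama} its derived reduction modulo $\hbar^j$ is perfect over $k/\hbar^j$. So it defines a $B$-morphism $\Spec k/\hbar^j\to\sM_{B/\gm^j}$ for every $j$. An element of $B$ which vanishes on $\gM$ thus lies in the kernel of every $y$, and is zero. In other words, $B\to\Gamma(\gM,\sO)$ is injective.

We apply Lemma \ref{lem lying over} successively to the parameters $\hbar,t_1,\dots,t_l$. It shows that $\C[[u]]\to\Gamma(\gM\times_BB/I,\sO)$ is injective. So no power of $u$ vanishes on all the stacks $\sM_{\C[u]/u^j}$.

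Choose a smooth surjection $\Spec R_1\to\sM$. Since its source is affine, it lifts to a compatible system of smooth surjections $\Spec R_j\to\sM_{\C[u]/u^j}$ by \cite[Thm 1.4]{Ol06}. The ring $R_\infty=\varprojlim R_j$ is topologically of finite type over $\C[[u]]$, and $u$ is not nilpotent in it. A maximal ideal of the non-zero affinoid algebra $R_\infty[1/u]$ gives a $\C[[u]]$-homomorphism $R_\infty\to W$ to a finite extension $W=\C[[w]]$.

We obtain a compatible system of $E_{W/w^j}$-modules $N_j$, where $N_1$ corresponds to a sheaf in $\sM$. Put $\sF_j=N_j\Lt_{E_{W/w^j}}G_{W/w^j}$. These complexes are compatible with derived base change, and $\sF_1$ is that sheaf. By induction on $j$, each $\sF_j$ is a coherent module concentrated in degree zero. It is flat because its derived reduction is concentrated in degree zero.
\end{proof}

\section{Deformations of Lagrangian cycles}\label{sec cycles}

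In this section $M$ is a simple holonomic module satisfying \eqref{star}, for example any simple holonomic $\WKB$-module. We denote by $\Chow_M$ the connected component of the Chow variety of $X$ which contains $[M]$. We begin with the formal statement.

\begin{Thm}\label{thm formal}
Let $(\sX_u,\sigma_u)$ be a symplectic deformation of $X$ over $\C[[u]]$ with $[\sigma_u]\gamma=0$. Then there is a semistable sheaf $F'$ on $X$ with $[F']\in\Chow_M$ which, after a finite base change to $W=\C[[w]]$, extends to a compatible system of flat twisted coherent sheaves on $\sX_u\times W/w^j$. The twist is a constant cocycle with values in $1+wW$. It can be taken to be trivial if $H^{0,2}\cdot\gamma=0$.
\end{Thm}

\begin{proof}
We form the family $(\sA,\kappa)$ of \ref{subsec family}. Consider the stack of semistable sheaves with the Hilbert polynomial of $F$. Let $\sM$ be the union of those connected components which contain a sheaf with cycle $[M]$. All sheaves in $\sM$ have their cycle in $\Chow_M$. By Proposition \ref{prop translation} the hypothesis of Proposition \ref{prop closed} is satisfied. Modulo $I$, the sheaf $\sA$ is the structure sheaf of $\sX_u$, and $\kappa=e^q$. Finally, we have chosen $q=0$ if $H^{0,2}\cdot\gamma=0$.
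\end{proof}

\begin{Thm}\label{thm main}
Let $f:\sX\to S$ be a smooth projective morphism to a smooth connected complex variety, with fibre $X$ over $0\in S$. Suppose that $\gamma$ extends to a section $(\gamma_s)$ of $R^{2n}f_*\Z$ consisting of Hodge classes. Then the relative Chow variety of $\sX/S$ has an irreducible component which meets $\Chow_M$ and maps onto $S$. In particular, every $\gamma_s$ is the class of an effective cycle on $X_s$. This cycle is Lagrangian for a suitable symplectic form on $X_s$.
\end{Thm}

\begin{proof}
The kernels $V_s\subset H^2(X_s,\Q)$ of multiplication by $\gamma_s$ form a subvariation of Hodge structure. So the spaces $V_s^{2,0}$ form a holomorphic vector bundle, and $\sigma$ lies in its fibre over $0$.

The relative Chow variety of $n$-cycles of a given degree is projective over $S$, see \cite[I.3]{Ko96}. Finitely many of its irreducible components meet $\Chow_M$, and their images are closed. Suppose that none of these images is $S$. Then there is a germ of a smooth curve through $0$, with parameter $u$, which is not contained in their union. We extend $\sigma$ to a section $\sigma_u$ of $V^{2,0}$ along this curve and apply Theorem \ref{thm formal}. By Lemma \ref{lem twisted cycle}, the cycle $[F']\in\Chow_M$ is the specialization of an effective cycle on the generic fibre of $\sX_W$. This defines a $W$-point of the relative Chow variety. An irreducible component containing it meets $\Chow_M$, and its image contains the curve. This is a contradiction.

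The cohomology class is locally constant in a family of cycles. So the cycles on $X_s$ which belong to the component we have found have class $\gamma_s$.

The image of $\operatorname{Sym}^nV_s\to H^{2n}(X_s,\Q)$ has a non-zero $(2n,0)$-part for $s=0$, hence for all $s$. So there is $\sigma_s\in V_s^{2,0}$ with $\sigma_s^n\neq0$. As $c_1(X_s)=0$, this form is symplectic. By the positivity argument of Lemma \ref{lem annihilator} it vanishes on every effective cycle of class $\gamma_s$.
\end{proof}

In particular, if $[M]$ is an isolated point of the Chow variety of $X$, then the cycle $[M]$ itself deforms over $S$.

\begin{Thm}\label{thm kuranishi}
Let $X$ be irreducible symplectic and let $\Def(X)_\gamma$ be the Hodge locus of $\gamma$ in the Kuranishi space of $X$. For $s\in\Def(X)$ close to $0$, the class $\gamma$ is represented by an effective Lagrangian cycle on $X_s$ if and only if $s\in\Def(X)_\gamma$.
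\end{Thm}

\begin{proof}
The condition is clearly necessary. For the converse, take a non-constant germ of a disc in $\Def(X)_\gamma$ through $0$, with parameter $u$, and extend $\sigma$ to a relative symplectic form $\sigma_u$. Over the disc $V$ is a subvariation of Hodge structure. It contains $H^{2,0}$ at the origin, hence everywhere. So $[\sigma_u]\gamma=0$ and $H^{0,2}\cdot\gamma=0$. Theorem \ref{thm formal} gives an untwisted formal deformation of a sheaf $F'$.

The sheaf $F'$ has a convergent versal deformation relative to the disc, see \cite{ST81} and \cite[\S5]{BF03}. Our formal deformation is induced from it, so $u$ is not nilpotent on its base. Hence $F'$ deforms to all fibres over a smaller disc. The deformed sheaves have dimension $n$, and their cycles have class $\gamma$.

The cycles of class $\gamma$ in the fibres over a small neighbourhood of $0$ have bounded volume for a continuous family of K\"ahler metrics. So their space is proper over the base \cite{Fu78}, and its image is an analytic subset. This subset contains every curve germ in $\Def(X)_\gamma$ through $0$, so it contains the germ $\Def(X)_\gamma$. The cycles are Lagrangian by the same positivity argument as before.
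\end{proof}

\begin{Ex}
Simplicity cannot be omitted. Let $C_1$ and $C_2$ be disjoint smooth rational curves on a projective K3 surface. Each is the cycle of a holonomic $\WKB$-module, and the direct sum of these modules has a class $\gamma$ with $\gamma^2=-4$. At a very general point of $\Def(X)_\gamma$ the Picard group is $\Z\gamma$, so the surface contains no curves.
\end{Ex}

For irreducible subvarieties only the existence of some module matters.

\begin{Cor}\label{cor irreducible}
Let $Y\subset X$ be an irreducible Lagrangian subvariety, with arbitrary singularities, which is the support of a holonomic module over some quantization of $X$. Then Theorems \ref{thm main} and \ref{thm kuranishi} apply to a positive multiple of $Y$. In particular, the variational Hodge conjecture holds for the class of $Y$.
\end{Cor}

\begin{proof}
By Gabber's theorem, every non-zero coherent subquotient without $\hbar$-torsion has cycle $mY$ with $m>0$. Choose one, say $M$, for which $m$ is minimal. A non-zero coherent submodule $M'\subset M$ has the same multiplicity. So $M/M'$ modulo its $\hbar$-torsion has multiplicity zero and vanishes. Hence $M'$ is a lattice and $M$ is simple. Condition \eqref{star} holds by Lemma \ref{lem star}.
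\end{proof}

The proof of the next corollary is a simple case of the codimension three extension theorem of Kashiwara and Vilonen \cite{KV14}. A related limit argument is used in \cite[\S3]{MSY26}.

\begin{Cor}\label{cor codim three}
Let $Y\subset X$ be an irreducible Lagrangian subvariety whose singular locus $Z$ has codimension at least three in $Y$. Suppose that the canonical bundle of $Y\setminus Z$ has a square root. Then Theorems \ref{thm main} and \ref{thm kuranishi} apply to the cycle $Y$.
\end{Cor}

\begin{proof}
By \cite{DS07} there is a coherent $\WKB$-module $M^\circ$ on $X\setminus Z$, without $\hbar$-torsion, whose reduction is a line bundle $L$ on $Y\setminus Z$. Let $j:X\setminus Z\to X$ be the inclusion. The sheaf $j_*L$ is coherent by the theorem of Trautmann, Frisch--Guenot and Siu \cite[Thm 1.7]{KV14}, applied to local finite projections of $Y$. Since $L$ has depth $n$ and $\dim Z\leq n-3$, the sheaf $Q=R^1j_*L$ is coherent as well, by the finiteness theorem for local cohomology \cite[Ch.~II]{BS76}.

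Put $N_i=j_*(M^\circ/\hbar^i)$. The exact sequences
\[
0\to j_*L\to N_{i+1}\to N_i\to Q
\]
show by induction that the $N_i$ are coherent. Let $Q_i$ and $L_i$ be the images of $N_i$ in $Q$ and in $N_1$. Multiplication by $\hbar$ identifies $N_i$ with the kernel of $N_{i+1}\to N_1$ and commutes with the maps to $Q$. Hence $Q_i\subset Q_{i+1}$ and $Q_{i+1}/Q_i\cong L_{i+1}/L_{i+2}$. As $Q$ is noetherian, the $L_i$ stabilize, say to $L'$.

By induction on $i$, the images of the maps $N_l\to N_i$ stabilize for $l\gg0$ to submodules $N'_i$, and the sequences $0\to N'_i\xrightarrow{\hbar}N'_{i+1}\to L'\to0$ are exact. So $M=\varprojlim N'_i$ is a coherent module without $\hbar$-torsion and with reduction $L'$. Its cycle is $Y$, and it is simple by the proof of Corollary \ref{cor irreducible}.
\end{proof}

\subsection{Vista}
Two questions remain open here. First, the cycle which we deform lies in $\Chow_M$, but we have not shown that it can be taken to be $[M]$, nor that any deformation space is smooth. We expect that $[M]$ itself always deforms. Second, we do not treat Lagrangian subvarieties which carry no holonomic module. Even for a smooth subvariety the existence of a module is a topological condition, so our theorems do not contain Voisin's. A geometric description of the cycles of simple holonomic modules would turn Theorem \ref{thm main} into a construction of algebraic cycles on general members of families, starting from reducible cycles on special members.

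\appendix
\section{Commutative algebra}

\begin{Lem}\label{lem nakayama}
Let $(C,\gm)$ be a local Artin $\C$-algebra with residue field $\C$. Let $E$ be a dg $C$-algebra which is K-flat over $C$, and let $N$ be a dg $E$-module. If $N\Lt_C\C$ is perfect over $E\otimes_C\C$, then $N$ is perfect over $E$.
\end{Lem}

\begin{proof}
We have to show that $\bigoplus\RHom_E(N,Q_i)\to\RHom_E(N,\bigoplus Q_i)$ is a quasi-isomorphism for every family of dg modules $Q_i$. If the $Q_i$ are killed by $\gm$, this follows from the hypothesis by adjunction. In general we use the finite filtration by the submodules $\gm^jQ_i$.
\end{proof}

\begin{Lem}\label{lem lying over}
Let $B$ be a formal power series ring over $\C$ and let $z$ be a member of a regular system of parameters. Let $\gM$ be a formal scheme which is proper over $\Spf B$. If $B\to\Gamma(\gM,\sO)$ is injective, then so is $B/z\to\Gamma(\gM\times_BB/z,\sO)$.
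\end{Lem}

\begin{proof}
The $z$-power torsion of $\sO_\gM$ is coherent and is killed by a fixed power of $z$. Let $\sO'$ be the quotient by it. Then $B\to B':=\Gamma(\gM,\sO')$ is still injective, since $B$ is a domain. By the finiteness theorem for proper formal schemes \cite[Thm 3.4.2]{EGA3}, $B'$ is finite over $B$. The ideal $zB$ is prime, so lying over gives $zB'\cap B=zB$. As $z$ is not a zero divisor on $\sO'$, the ring $B'/zB'$ injects into $\Gamma(\gM,\sO'/z)$. Hence $B/z\to\Gamma(\gM,\sO'/z)$ is injective. This map factors through $\Gamma(\gM,\sO/z)$.
\end{proof}

\begin{Lem}\label{lem twisted cycle}
Let $\sX$ be smooth and projective over $W=\C[[w]]$. Let $(\sF_j)$ be a compatible system of flat twisted coherent analytic sheaves on the schemes $\sX\times W/w^j$, such that $\sF_1$ has dimension $n$. Then $[\sF_1]$ is the specialization of an effective $n$-cycle on the generic fibre of $\sX$.
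\end{Lem}

\begin{proof}
Let $\widehat\sO$ be the limit of the analytic structure sheaves of the $\sX\times W/w^j$. Then $\sF=\varprojlim\sF_j$ is a twisted coherent $\widehat\sO$-module without $w$-torsion \cite[\S1.2]{KS12}. By GAGA and Grothendieck's existence theorem, every coherent ideal of $\widehat\sO$ comes from an ideal on $\sX$. This applies to the Fitting ideals of twisted modules, because they do not depend on the twist.

Let $Z_i\subset\sX$ be the reduced irreducible components of the zero scheme of the zeroth Fitting ideal of $\sF$, and let $I_i$ be their ideals. Their special fibres lie in the support of $\sF_1$. A product of the $I_i$ kills $\sF$. So $\sF$ has a finite filtration in which every quotient $\sG$ is killed by some $I_i$. The cycle
\[
\operatorname{sp}(\sG)=[\sG/w\sG]-[\ker(w:\sG\to\sG)]
\]
is additive in $\sG$, and $\operatorname{sp}(\sF)=[\sF_1]$. It suffices to show that each $\operatorname{sp}(\sG)$ is the specialization of an effective cycle.

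If $Z_i$ lies in the special fibre, then $\operatorname{sp}(\sG)=0$. Otherwise, let $\rho$ be the least integer such that the $\rho$-th Fitting ideal of $\sG$ is not contained in $I_i$. We claim that $\operatorname{sp}(\sG)=\rho\cdot\operatorname{sp}(\sO_{Z_i})$. To compare the coefficients of an $n$-dimensional component $Y'$ of the special fibre of $Z_i$, we complete the stalks at a closed point of $Y'$ and localize at a minimal prime of $Y'$. By excellence, $\sO_{Z_i}$ becomes a reduced local ring of dimension one. All its minimal primes lie over the generic point of $Z_i$, so $\sG$ has rank $\rho$ at each of them. The claim now follows from \cite[Lem.~A.2.7]{Fu98}. Finally, $\operatorname{sp}(\sO_{Z_i})$ is the specialization of the $n$-cycle of the generic fibre of $Z_i$.
\end{proof}

\end{document}
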